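\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\QQ{\mathbf{Q}}\def\ZZ{\mathbf{Z}}\def\CC{\mathbf{C}}\def\FF{\mathbf{F}}\def\PP{\mathbf{P}}
\def\calE{\mathcal{E}}\def\calO{\mathcal{O}}\def\calL{\mathcal{L}}\def\calB{\mathcal{B}}
\def\fa{\mathfrak{a}}\def\fb{\mathfrak{b}}\def\fd{\mathfrak{d}}\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}\def\fq{\mathfrak{q}}\def\fv{\mathfrak{v}}\def\fX{\mathfrak{X}}
\def\Pic{\mathrm{Pic}}\def\ord{\mathrm{ord}}\def\rank{\operatorname{rank}}

\begin{document}

\title[Heegner points and potential density]{Heegner points and potential density on elliptic surfaces with a torsion section}
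\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that rational points are potentially dense on every elliptic surface over $\PP^1_\QQ$ which has a non-zero torsion section and whose singular fibres lie over rational points. The surface need not be isotrivial, and its geometric genus is arbitrary. The same holds when the singular fibres lie over the non-rational points of a suitable imaginary quadratic field, and for elliptic fibrations over $\PP^n$ which degenerate along rational hyperplanes. These are cases of Campana's conjecture. The main step is to construct a single ring class field over which all elliptic curves congruent to a given one, subject to a Frobenius condition at their bad primes, have Heegner points of infinite order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rational points on a variety over a number field are \emph{potentially dense} if they are Zariski dense over some finite extension. Campana \cite{Cam} conjectured that this holds for every special variety. See also \cite{HT} for an earlier conjecture of this kind. An elliptic surface $S\to\PP^1$ with a section is special, so one expects infinitely many of its fibres to have positive rank over one fixed number field.

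This is clear for rational surfaces, and Bogomolov--Tschinkel \cite{BT} proved it for elliptic K3 surfaces by finding non-torsion multisections of genus at most one. For surfaces of large geometric genus no general supply of such curves is known. Grant--Manduchi \cite{GM} treated non-isotrivial surfaces by means of root numbers, assuming the Birch--Swinnerton-Dyer conjecture and a conjecture of Deligne and Gross.

In this article we prove the conjecture unconditionally for surfaces with a torsion section, under a condition on the fields of definition of the singular fibres. We assume nothing about the geometric genus, the Mordell--Weil rank, the types of the singular fibres or the root numbers. The points we construct are Heegner points on the individual fibres.

\subsection{Main results}
Let $U\subset\PP^n_\QQ$ be a dense open subset, where $n\geq1$. Let $\calE\to U$ be an elliptic scheme and $\ell$ a prime. We consider the hypothesis
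\begin{equation*}\tag{$\mathrm{Tor}_\ell$}
\text{\emph{the generic fibre of $\calE$ has a point of order $\ell$ over $\overline{\QQ}(U)$.}}
\end{equation*}

\begin{thm}\label{main}
Let $\calE_1,\dots,\calE_s$ be elliptic schemes over $U$ such that $\calE_i$ satisfies $(\mathrm{Tor}_{\ell_i})$. Assume one of the following conditions.
\begin{itemize}
\item[(A)] The complement of $U$ is a finite union of hyperplanes defined over $\QQ$.
\item[(B)] We have $n=1$, and there is an imaginary quadratic field $K$, in which $\ell_1,\dots,\ell_s$ split, such that every point of the complement of $U$ has residue field $K$.
\end{itemize}
Then for every $r\geq1$ there is a number field $L$ such that
\[
\{t\in U(\QQ):\ \rank\calE_{i,t}(L)\geq r\text{ for }i=1,\dots,s\}
\]
is not thin in $\PP^n(\QQ)$. In particular the $L$-points of $\calE_1\times_U\cdots\times_U\calE_s$ are Zariski dense.
\end{thm}

For example, let $f\in\QQ[t]$ be a product of $2k$ distinct linear factors, prime to $t(t-1)(4t-1)$. Case (A) applies to the surfaces
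\[
f(t)y^2=x(x-1)(x-t)\qquad\text{and}\qquad f(t)y^2=x(x^2+x+t).
\]
Case (B), with $K=\QQ(\sqrt{-7})$, applies to
\[
\prod_{j=3}^{k+2}(t^2+7j^2)\cdot y^2=x(x-4t^2-7)(x+t^2+28).
\]
All three are non-isotrivial and have geometric genus $k$. They have Kodaira dimension one when $k\geq2$.

Theorem \ref{main} rests on a statement about Heegner points which is uniform in the elliptic curve. We call two elliptic curves over $\QQ$ \emph{congruent modulo $\ell$} if their $\ell$-torsion Galois modules have isomorphic semisimplifications. For an imaginary quadratic field $K$, let $\calO_c$ be its order of conductor $c$ and let $K[c]$ be the corresponding ring class field.

\begin{definition}\label{adm}
Let $p$ be a prime. A \emph{$p$-character} of $K$ is a homomorphism $\eta$ from $\Pic(\calO_{p^2})$ to a cyclic $p$-group which does not factor through $\Pic(\calO_K)$. We regard it as a character of the ideals of $\calO_K$ prime to $p$. A prime $v\neq p$ is \emph{$\eta$-admissible} if
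\begin{enumerate}
\item $v\calO_K=\fv\bar\fv$ splits in $K$;
\item $\eta(\fv)\neq1$.
\end{enumerate}
\end{definition}

Since $\eta(\bar\fv)=\eta(\fv)^{-1}$, the choice of $\fv$ does not matter. By the Chebotarev theorem, the $\eta$-admissible primes have relative density at least $1-1/p$ among the split primes.

\begin{thm}[Uniform non-vanishing]\label{uniform}
Let $E_0$ be an elliptic curve over $\QQ$ and $\ell$ a prime. Let $\Sigma$ be a finite set of primes containing $2,3,\ell$ and the bad primes of $E_0$, and put $M=\prod_{v\in\Sigma,\,v\neq\ell}v^{10}$. Let $K$ be an imaginary quadratic field in which $\ell$ splits.

For every sufficiently large prime $p$ there is a $p$-character $\eta$ of $K$ with the following property. If $E/\QQ$ is congruent to $E_0$ modulo $\ell$, and every bad prime of $E$ outside $\Sigma$ is $\eta$-admissible, then
\[
\rank E(K[Mp^2])\geq p-1 .
\]
\end{thm}

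Here is an outline of the proofs. The newform of $E$, with finitely many Euler factors removed, has an $\ell$-adic primitive on the ordinary locus of a modular curve. Its values at CM points detect Heegner points of infinite order. Modulo $\ell$, this primitive is obtained from the primitive of $E_0$ by applying one Euler factor for each prime at which the level has been raised. The primitive of $E_0$ is a fixed non-constant function modulo $\ell$, so it has a non-zero component at a ring class character whose order is divisible by $p$. At this character the Euler factors of admissible primes are units, which gives Theorem \ref{uniform}. Under $(\mathrm{Tor}_\ell)$ all rational fibres of $\calE$ are congruent, and it remains to find fibres whose new bad primes are admissible. We use the Green--Tao theorem in case (A) and a sieve in case (B).

The closest earlier work is that of Kriz--Li \cite{KL}. They compare the $\ell$-adic logarithms of Heegner points on congruent curves through $q$-expansions, using the primitives that appear in \cite{BDP}. Section 2 follows their method. They work with the trace of the Heegner point to $K$ and apply the congruence to quadratic twists, assuming that $E_0(\QQ)[2]=0$ and that a certain logarithm is a unit. Passing to ring class characters of large order removes the need for such hypotheses. In particular it allows reducible $\ell$-torsion, as our families require. Non-vanishing modulo $\ell$ in ring class towers goes back to Vatsal \cite{Vat} and Cornut \cite{Cor}, but we need only an elementary form of it.

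Linear patterns of primes were used to control the bad primes in a fibration in \cite{HSW}, and to control ranks in \cite{KP} and \cite{Zyw}. In the last two papers the points of infinite order come from sections. Recently Colliot-Th\'el\`ene--Skorobogatov \cite{CS} combined linear patterns with the results on small Selmer corank announced by OpenAI (see \cite{OAI}). They obtain Hasse principles for certain pencils of genus one curves whose singular fibres lie over rational points. Our proof uses neither Selmer groups nor a converse theorem.

We do not prove Campana's conjecture for all elliptic surfaces. Conditions (A) and (B) are used only to find fibres with admissible bad primes, and we do not know how to do this for an arbitrary discriminant.

\subsection{Notations and conventions}
We regard $\overline\QQ$ as a subfield of $\CC$. In Sections 2 and 3 we fix $E_0,\ell,\Sigma,M,K$ as in Theorem \ref{uniform}, together with an embedding $\iota:\overline\QQ\hookrightarrow\overline\QQ_\ell$. The letter $v$ always denotes a rational prime.

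By \cite{BCDT}, an elliptic curve $E/\QQ$ of conductor $N$ has a newform $f_E=\sum a_j(E)q^j$ and a non-constant morphism $\varphi:X_0(N)\to E$ over $\QQ$. We let $\omega$ be the invariant differential on $E$ with $\varphi^*\omega=f_E\,dq/q$. Recall that $\ord_v N\leq8$ for all $v$, and $\ord_vN\leq2$ for $v\geq5$.

Thin sets are understood in the sense of \cite[Chapter 3]{Ser}. A thin subset of $\PP^1(\QQ)$ has $O(X)$ points of height at most $X$ \cite[\S3.4]{Ser}.

\section{Primitives of newforms on the ordinary locus}

\subsection{The ordinary locus}
For $md\mid m'$ we have the degeneracy map
\[
V_d:X_0(m')\to X_0(m),\qquad (A,C)\mapsto(A/C[d],\,C[md]/C[d]).
\]
It is defined over $\QQ$, it preserves the cusp $\infty$, and $V_d^*q=q^d$.

Let $m\geq5$ be prime to $\ell$. Then $X_0(m)$ has a smooth proper model over $\ZZ_\ell$ with geometrically irreducible fibres. Let $\fX(m)$ be the complement of the supersingular points in its $\ell$-adic completion. The rigid generic fibre $X^{\ord}(m)$ of $\fX(m)$ is a smooth connected affinoid curve. The $q$-expansion map
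\[
\calO(\fX(m))\to\ZZ_\ell[[q]]
\]
is injective, and it stays injective modulo $\ell$ because the special fibre is integral. Degeneracy maps between levels prime to $\ell$ induce morphisms of these formal schemes. Adding the canonical subgroup of order $\ell^{10}$ to the level structure gives a rigid morphism
\[
\mathrm{can}:X^{\ord}(m)\to X_0(\ell^{10}m)^{\mathrm{an}},
\]
which preserves $\infty$ and the parameter $q$.

We use the following facts about Katz's ring $\mathbf V\subset\ZZ_\ell[[q]]$ of generalized $\ell$-adic modular forms of tame level $\Gamma_1(m)$. See \cite[Chapter V]{Kat} and also \cite[\S2]{KL}.
\begin{enumerate}
\item The ring $\mathbf V$ is closed under uniform limits of $q$-expansions. The group $\ZZ_\ell^\times\times(\ZZ/m)^\times$ acts on it, with invariants $\calO(\fX(m))$. We say that an element has weight $k$ if $(z,a)$ acts on it by $z^k$.
\item A cusp form of weight $2$ on $\Gamma_0(\ell^{10}m)$ with integral $q$-expansion is an element of $\mathbf V$ of weight $2$.
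\item The operator $\theta=q\,d/dq$ preserves $\mathbf V$ and raises weights by $2$.
\end{enumerate}

\subsection{Primitives and points of infinite order}
Let $Q$ be a square-free positive integer prime to $\Sigma$, and let $\Sigma_Q=\Sigma\cup\{v: v\mid Q\}$. Let $E/\QQ$ have good reduction outside $\Sigma_Q$, and let $N$ be its conductor. Put $D=\prod_{v\in\Sigma_Q}v^2$, so that $ND\mid\ell^{10}MQ^4$. We define
\[
f^\flat=\sum_{(j,D)=1}a_j(E)q^j,\qquad F_{E,Q}=\sum_{(j,D)=1}\frac{a_j(E)}{j}\,q^j\in\ZZ_\ell[[q]].
\]
Each Euler polynomial of $E$ has degree at most two, so there are integers $c_d$ with
\begin{equation}\label{deplete}
f^\flat(q)=\sum_{d\mid D}c_d\,f_E(q^d).
\end{equation}

\begin{lemma}\label{primitive}
The series $F_{E,Q}$ belongs to $\calO(\fX(MQ^4))$.
\end{lemma}
\begin{proof}
By \eqref{deplete}, $f^\flat$ is a cusp form of weight $2$ on $\Gamma_0(\ell^{10}MQ^4)$. Hence $\theta^{(\ell-1)\ell^a-1}f^\flat$ is an element of $\mathbf V$ of weight $2(\ell-1)\ell^a$. Only exponents prime to $\ell$ occur in $f^\flat$, so these elements converge uniformly to $F_{E,Q}$ as $a\to\infty$. Their weight characters converge uniformly to $1$. The limit is therefore invariant.
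\end{proof}

For $d\mid D$ put $\varphi_d=\varphi\circ V_d:X_0(\ell^{10}MQ^4)\to E$. This morphism is defined over $\QQ$.

\begin{proposition}\label{detect}
Let $x,x'\in X^{\ord}(MQ^4)(\overline\QQ_\ell)$ satisfy $F_{E,Q}(x)\neq F_{E,Q}(x')$. Then for some $d\mid D$ the point $\varphi_d(\mathrm{can}(x))-\varphi_d(\mathrm{can}(x'))$ has infinite order.
\end{proposition}
\begin{proof}
Write $F=F_{E,Q}$ and consider the rigid morphism
\[
\Phi=\sum_{d\mid D}\frac{Dc_d}{d}\,(\varphi_d\circ\mathrm{can}):X^{\ord}(MQ^4)\to E^{\mathrm{an}}.
\]
We have $\varphi_d^*\omega=d\,f_E(q^d)\,dq/q$. So \eqref{deplete} gives $\Phi^*\omega=Df^\flat\,dq/q=D\,dF$ near $\infty$, and hence everywhere by connectedness.

For large $a$, the exponential of $E$ is an injective analytic homomorphism $\exp$ from the additive disc $\{|z|\leq|\ell^a|\}$ to $E^{\mathrm{an}}$, with $\exp^*\omega=dz$. Since $|F|\leq1$, the morphism $\ell^a\Phi-\exp(\ell^aDF)$ is defined on all of $X^{\ord}(MQ^4)$, and its differential is zero. It is thus constant on a small disc. As the source is smooth and connected, it is constant. Therefore
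\[
\ell^a\bigl(\Phi(x)-\Phi(x')\bigr)=\exp\bigl(\ell^aD(F(x)-F(x'))\bigr).
\]
The right side has infinite order, because the disc is torsion-free and $\exp$ is injective. The left side is an integral combination of the points in the statement.
\end{proof}

\subsection{Raising the level}
Put $F_0=F_{E_0,1}\in\calO(\fX(M))$. Define $b_d\in\ZZ_\ell$ for $d\mid Q^2$ by the identity of Dirichlet polynomials
\begin{equation}\label{euler}
\sum_{d\mid Q^2}b_d\,d^{-z}=\prod_{v\mid Q}\Bigl(1-\frac{a_v(E_0)}{v}\,v^{-z}+\frac1v\,v^{-2z}\Bigr).
\end{equation}

\begin{proposition}\label{congruence}
If $E$ is congruent to $E_0$ modulo $\ell$, then in $\calO(\fX(MQ^4))$ we have
\[
F_{E,Q}\equiv\sum_{d\mid Q^2}b_d\,(F_0\circ V_d)\pmod\ell .
\]
\end{proposition}
\begin{proof}
The factors in \eqref{euler} are the inverses of the Euler factors of $\sum a_j(E_0)j^{-1-z}$ at the primes dividing $Q$. So the right side has $q$-expansion $F_{E_0,Q}$. For $v\notin\Sigma_Q$ both curves have good reduction and $v\neq\ell$, so $a_v(E)\equiv a_v(E_0)\pmod\ell$. The Hecke recursions give $a_j(E)\equiv a_j(E_0)\pmod\ell$ for all $j$ prime to $D$. The two sides therefore have congruent $q$-expansions.
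\end{proof}

\section{Heegner points on congruent elliptic curves}

\subsection{CM points}
The reduction of $F_0$ modulo $\ell$ has $q$-expansion $q+\cdots$. It is thus a non-constant rational function on $X_0(M)_{\FF_\ell}$. Let $\delta$ be its degree. We fix a prime
\begin{equation}\label{large}
p>\max(\delta,\,1+\max\Sigma)
\end{equation}
and put $\calO=\calO_{Mp^2}$ and $\Gamma=\Pic(\calO)$. The Artin map $\fb\mapsto\sigma_\fb$ identifies $\Gamma$ with $\mathrm{Gal}(K[Mp^2]/K)$.

For each prime $v\nmid Mp$ which splits in $K$, choose a prime $\fv$ above it and regard it as an invertible ideal of $\calO$. For $v=\ell$ we choose the prime $\fl$ induced by $\iota$. If $m$ is a product of such primes, let $\fm=\prod\fv^{\ord_vm}$, so that $\calO/\fm\cong\ZZ/m$. We define $\fd$ from $d$ in the same way.

The group $\calO_{p^2}/\calO$ is cyclic of order $M$. So every invertible fractional $\calO$-ideal $\fa$ gives a point
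\[
x_m(\fa)=\bigl(\CC/\fa,\ (\fa\calO_{p^2}+\fm^{-1}\fa)/\fa\bigr)\in X_0(Mm),
\]
which depends only on the class of $\fa$ in $\Gamma$. No splitting condition is needed at the primes dividing $M$. By the main theorem of complex multiplication \cite[Theorem 5.4]{Shi}, this point is defined over $K[Mp^2]$ and
\begin{equation}\label{galois}
\sigma_\fb\,x_m(\fa)=x_m(\fb^{-1}\fa).
\end{equation}
Comparing lattices prime by prime, we find that for $md\mid m'$
\begin{equation}\label{degeneracy}
V_d\,x_{m'}(\fa)=x_m(\fd^{-1}\fa).
\end{equation}

The prime $\ell$ splits in $K$ and does not divide the conductor of $\calO$. Hence $A=\CC/\fa$ has good ordinary reduction at $\iota$, and its $\ell$-divisible group is the product of its connected part $A[\fl^\infty]$ and its \'etale part $A[\bar\fl^\infty]$. This has two consequences.

First, for $\ell\nmid m$ the point $x_m(\fa)$ lies in $X^{\ord}(Mm)$, and
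\begin{equation}\label{canonical}
\mathrm{can}(x_m(\fa))=x_{\ell^{10}m}(\fa).
\end{equation}
Second, $A$ is the Serre--Tate canonical lift of its reduction, so it is determined by that reduction. The curves $\CC/\fa$ for $\fa\in\Gamma$ are pairwise non-isomorphic. Hence \emph{the points $x_1(\fa)$, $\fa\in\Gamma$, have pairwise distinct reductions}.

\subsection{Non-vanishing modulo $\ell$}
The group ring $\Lambda=\overline\FF_\ell[\Gamma]$ acts on functions $H:\Gamma\to\overline\FF_\ell$ by $([\fb]H)(\fa)=H(\fb^{-1}\fa)$. Let $G(\fa)\in\overline\FF_\ell$ be the reduction of $F_0(x_1(\fa))$. By the class number formula for orders, the kernel of $\Gamma\to\Pic(\calO_{Mp})$ has order $p$. Let $\tau$ be a generator of this kernel.

\begin{lemma}\label{character}
There is a character $\chi:\Gamma\to\overline\FF_\ell^\times$ with $\chi(\tau)\neq1$ such that
\[
e\cdot(1-[\tau])G\neq0\quad\text{for every }e\in\Lambda\text{ with }\chi(e)\neq0.
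\]
The $p$-primary component $\eta$ of $\chi$ factors through $\Pic(\calO_{p^2})$ and is a $p$-character.
\end{lemma}
\begin{proof}
The points $x_1(\fa)$ have distinct reductions, so $G$ takes each value at most $\delta$ times. Since $p>\delta$, the function $H=(1-[\tau])G$ is non-zero. Choose a maximal ideal of $\Lambda$ containing the annihilator of $H$. It is the kernel of a character $\chi$, and $eH\neq0$ whenever $\chi(e)\neq0$. The element $\sum_{j=0}^{p-1}[\tau]^j$ annihilates $H$, so $\chi$ kills it. As $p\neq\ell$, this forces $\chi(\tau)\neq1$, and hence $\eta(\tau)\neq1$.

The kernel of $\Gamma\to\Pic(\calO_{p^2})$ has order $M\prod_{v\mid M}(1-\epsilon_K(v)/v)$, where $\epsilon_K$ is the quadratic character of $K$. This order is prime to $p$ by \eqref{large}, so $\eta$ factors through $\Pic(\calO_{p^2})$. It does not factor through $\Pic(\calO_K)$, since $\tau$ has trivial image there.
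\end{proof}

\subsection{Proof of Theorem \ref{uniform}}
We take $p$ as in \eqref{large}, and $\chi,\eta$ as in Lemma \ref{character}. These choices do not involve $E$. Now let $E$ be as in the theorem, and let $Q$ be the product of its bad primes outside $\Sigma$. These primes split in $K$ and do not divide $Mp$. For $v\mid Q$ put
\[
e_v=1-\frac{a_v(E_0)}{v}[\fv]+\frac1v[\fv]^2\in\Lambda .
\]
Let $G_E(\fa)$ be the reduction of $F_{E,Q}(x_{Q^4}(\fa))$. Proposition \ref{congruence} and \eqref{degeneracy} give
\[
G_E=\sum_{d\mid Q^2}b_d\,[\fd]\,G=\Bigl(\prod_{v\mid Q}e_v\Bigr)G.
\]

Each $v\mid Q$ is $\eta$-admissible, so the order of $\chi(\fv)$ is divisible by $p$. By \eqref{large} we have $p\nmid\ell^2-1$, and thus $\chi(\fv)\notin\FF_{\ell^2}$. It follows that $\chi(\fv)$ is not a root of a quadratic polynomial over $\FF_\ell$. Hence $\chi(e_v)\neq0$. Lemma \ref{character} now shows that $(1-[\tau])G_E\neq0$. So there is an $\fa\in\Gamma$ with
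\[
F_{E,Q}(x_{Q^4}(\fa))\neq F_{E,Q}(x_{Q^4}(\tau^{-1}\fa)).
\]

For $d\mid D$ put $y_d=\varphi_d(x_{\ell^{10}Q^4}(\fa))\in E(K[Mp^2])$. By Proposition \ref{detect}, \eqref{canonical} and \eqref{galois}, one of the points $y_d-\sigma_\tau y_d$ has infinite order. The group $\langle\sigma_\tau\rangle$ of order $p$ therefore acts non-trivially on $E(K[Mp^2])\otimes\QQ$. A non-trivial rational representation of this group has dimension at least $p-1$. \qed

\section{Potential density}

\subsection{Fibres of an elliptic scheme}
Let $R\in\ZZ[x_0,\dots,x_n]$ be a non-zero form of positive degree, and let $U=\{R\neq0\}\subset\PP^n_\QQ$.

\begin{lemma}\label{fibres}
Let $\calE\to U$ be an elliptic scheme satisfying $(\mathrm{Tor}_\ell)$.
\begin{enumerate}
\item The curves $\calE_t$, $t\in U(\QQ)$, are all congruent modulo $\ell$.
\item There is a finite set of primes $\Sigma$ with the following property. If $t\in U(\QQ)$ is represented by $\mathbf x\in\ZZ^{n+1}$, then every bad prime of $\calE_t$ outside $\Sigma$ divides $R(\mathbf x)$.
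\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $W=\calE(\overline\QQ(U))[\ell]$, which is a non-zero Galois module. The scheme $\calE[\ell]$ is finite \'etale over the normal scheme $U$. So the elements of $W$ extend to sections over $U_{\overline\QQ}$, and evaluation at $t$ is a Galois-equivariant injection $W\to\calE_t[\ell]$. If $\dim W=2$ it is an isomorphism. If $\dim W=1$, the Weil pairing identifies its cokernel with $\mathrm{Hom}(W,\mu_\ell)$. In both cases the semisimplification is independent of $t$.

(2) For a suitable $\Sigma$, the scheme $\calE$ extends to an elliptic scheme over the open subscheme $\{R\neq0\}$ of $\PP^n_{\ZZ[1/\Sigma]}$. If $v\notin\Sigma$ and $v\nmid R(\mathbf x)$, then $\mathbf x$ defines a $\ZZ_v$-point of this subscheme.
\end{proof}

\subsection{Linear forms}
We use the following quantitative form of the Green--Tao theorem \cite{GT}. It is the case of the field $\QQ$ in \cite[Theorem A]{KMMSY}.

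\begin{theorem}\label{greentao}
Let $\calL$ be a set of primes of positive lower natural density. Let $S\subset\ZZ$ be a finite set with $0,1\in S$ and $S=-S$. For large $X$ there are $\gg X^2/(\log X)^{\#S}$ pairs of positive integers $(x,k)$ with $x+kS\subset\calL\cap[1,X]$.
\end{theorem}

\begin{proposition}\label{linear}
Let $l_1,\dots,l_h\in\ZZ[x_1,\dots,x_n]$ be linear forms, possibly zero, and let $\calL$ be a set of primes of positive lower natural density. Let $T\subset\PP^n(\QQ)$ be the set of points having an integral representative with $x_0+l_j(x_1,\dots,x_n)\in\calL$ for all $j$. Then $T$ is not thin.
\end{proposition}
\begin{proof}
Let $Z\subset\PP^n(\QQ)$ be thin. We use the affine chart $(u:1:w)$, where $w=(w_2,\dots,w_n)$. There are a non-zero $g_0\in\QQ[u,w]$ and finitely many irreducible $g_i\in\QQ[u,w,Y]$ of degree at least two in $Y$ with the following property: at each point of $Z$ in the chart, either $g_0$ vanishes or some $g_i$ has a rational root.

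By Hilbert's irreducibility theorem we can fix $w\in\QQ^{n-1}$ such that $g_0$ stays non-zero in $\QQ[u]$, and each $g_i$ stays irreducible in $\QQ[u,Y]$ with the same degree in $Y$. Then $Z$ meets the line $\{(u:1:w)\}$ in a thin subset of that line.

Let $\mathbf w\in\ZZ^n$ be a positive multiple of $(1,w)$, and apply Theorem \ref{greentao} to
\[
S=\{0,\pm1,\pm l_1(\mathbf w),\dots,\pm l_h(\mathbf w)\}.
\]
Each pair $(x,k)$ that it provides gives a point $(x:k\mathbf w)\in T$ on our line. Since $x$ and $x+k$ are distinct primes at most $X$, we have $\gcd(x,k)=1$ and $x,k\leq X$. We thus obtain $\gg X^2/(\log X)^{\#S}$ distinct values $x/k$ of height at most $X$. Only $O(X)$ of them give points of $Z$. Hence $T\not\subset Z$.
\end{proof}

\subsection{Norm forms}
In case (B) we cannot ask for prime values of the factors of the discriminant. We use instead that the proportion of inadmissible split primes tends to zero as $p$ grows. We need the fundamental lemma of sieve theory \cite[Lemma 6.3]{IK} in the following form.

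\begin{lemma}\label{sieve}
For every $\kappa\geq1$ there is a $u\geq1$ with the following property. Let $\Omega$ be a finite set. For each prime $v<z$ let $\Omega_v\subset\Omega$ and $0\leq g(v)\leq\min(3/4,\kappa/v)$. Suppose that for all square-free $d$ composed of primes less than $z$,
\[
\Bigl|\#\bigcap_{v\mid d}\Omega_v-Y\prod_{v\mid d}g(v)\Bigr|\leq\Xi d^2,
\]
where the intersection is $\Omega$ for $d=1$. Put $P=\prod_{v<z}(1-g(v))$. Then the number of elements of $\Omega$ lying in no $\Omega_v$ is between $\frac12YP-\Xi z^{3u}$ and $2YP+\Xi z^{3u}$.
\end{lemma}

Let $\gamma_1,\dots,\gamma_h:\ZZ^2\to\calO_K$ be injective homomorphisms, where $h\geq1$, and put $R=\prod_jN_{K/\QQ}\circ\gamma_j$. Let $\Sigma$ be a finite set of primes which contains the primes at most $4h$, the primes ramified in $K$, and the primes dividing the indices $[\calO_K:\gamma_j(\ZZ^2)]$.

\begin{proposition}\label{norm}
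Fix $s\geq1$. For every sufficiently large prime $p$ the following holds. Let $\eta_1,\dots,\eta_s$ be any $p$-characters of $K$, and let $\calL$ be the set of primes admissible for all of them. Then the set of $(x:y)\in\PP^1(\QQ)$, with $x,y$ coprime integers, for which every prime factor of $R(x,y)$ lies in $\Sigma\cup\calL$ is not thin.
\end{proposition}
\begin{proof}
We may assume $p\notin\Sigma$. Let $\calB$ consist of $p$ and of the split primes outside $\Sigma\cup\calL$. For $v\notin\Sigma$ each $\gamma_j$ induces an isomorphism $(\ZZ/v)^2\cong\calO_K/v$. So if $x,y$ are coprime, every prime factor of $R(x,y)$ outside $\Sigma$ is split. It is therefore enough to avoid the primes of $\calB$.

For $v\in\calB$ let $\rho(v)$ be the proportion of elements of $(\ZZ/v)^2$ at which $R$ vanishes. Then $\rho(v)\leq2h/v\leq1/2$. Put
\[
P(z)=\prod_{v\in\calB,\ v<z}(1-\rho(v)).
\]
Take $u$ from Lemma \ref{sieve} with $\kappa=2h$, and set $z=X^{1/(6u)}$ and $z'=z^{1/(12u)}$. Below, $X$ is large in terms of $p$, and \emph{all implied constants are independent of $p$ and of the $\eta_i$}. Mertens' theorem gives $P(z')\ll P(z)$ and $P(z)\gg(\log X)^{-2h}$.

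\smallskip
\emph{Step 1: small primes.} Let $\Omega^*$ be the set of $(x,y)\in[1,X]^2\cap\ZZ^2$ such that $R(x,y)$ has no prime factor $v\in\calB$ with $v<z$. Lemma \ref{sieve} applies with $Y=X^2$ and $\Xi\ll X$. It gives
\begin{equation}\label{lower}
\#\Omega^*\geq\tfrac13X^2P(z).
\end{equation}

\emph{Step 2: large primes.} Suppose that $(x,y)\in\Omega^*$ and that $R(x,y)$ has a prime factor in $\calB$. This prime is at least $z$, so it is not $p$. Hence for some $i$ and $j$ the element $\gamma=\gamma_j(x,y)$ satisfies
\[
(\gamma)=\fv\fb,\qquad \fv\text{ a split prime},\qquad N\fv\geq z,\qquad\eta_i(\fv)=1 .
\]
Here $|\gamma|\leq cX$ for a constant $c$. The integral ideal $\fb$ is prime to every $v\in\calB$ with $v<z$, and in particular to $p$. Moreover $Y_\fb:=X^2/N\fb\gg z$. We fix $i,j,\fb$ and bound the number of possible $\gamma\in\fb$. Each $\gamma$ determines $(x,y)$.

The map $\gamma\mapsto\eta_i((\gamma))$ is a character of $(\calO_K/p^2)^\times$ of $p$-power order. It is non-trivial by Definition \ref{adm}. The equation $\eta_i((\gamma))=\eta_i(\fb)$ therefore confines $\gamma$ to at most $p^3$ of the $p^4$ classes in $\fb/p^2\fb$. Let $\Omega$ be the set of $\gamma\in\fb$ which lie in these classes and satisfy $|\gamma|\leq cX$. We sieve it by the primes $v<z'$ other than $p$.
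\begin{itemize}
\item If $v\notin\calB$, we remove the $\gamma$ lying in $\fq\fb$ for some prime $\fq\mid v$. This is allowed because $(\gamma)\fb^{-1}$ is a prime above a rational prime at least $z$. Here $1-g(v)=\prod_{\fq\mid v}(1-1/N\fq)$.
\item If $v\in\calB$, then $\fb/v\fb\cong\calO_K/v\cong(\ZZ/v)^2$ through $\gamma_j$. We remove the classes on which $R$ vanishes. Here $g(v)=\rho(v)$.
\end{itemize}

The ideals of $\calO_K$ fall into finitely many homothety classes of lattices. So each coset of $dp^2\fb$ has $c'Y_\fb/(d^2p^4)+O(Y_\fb^{1/2})$ points in the disc $|\gamma|\leq cX$, where $c'$ depends only on $c$ and $K$. Lemma \ref{sieve} therefore applies with $z'$ in place of $z$, with $Y\ll Y_\fb/p$ and with $\Xi\ll p^3Y_\fb^{1/2}$. Its error term is $O(p^3Y_\fb z^{-1/4})$, which is negligible for large $X$. The number of possible $\gamma$ is thus
\[
\ll\frac{X^2}{p\,N\fb}\,P(z')\,\Pi,\qquad\text{where }\ \Pi=\prod_{v<z',\ v\notin\calB}\ \prod_{\fq\mid v}\Bigl(1-\frac1{N\fq}\Bigr).
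\]
The ideals $\fb$ which occur have norm at most $X^2$ and are prime to the $v\in\calB$ with $v<z'$. Hence
\[
\sum_\fb\frac1{N\fb}\leq\Pi^{-1}\prod_{z'\leq v\leq X^2}\Bigl(1-\frac1v\Bigr)^{-2}\ll\Pi^{-1}.
\]
We sum over $i,j,\fb$ and find that the number of $(x,y)\in\Omega^*$ for which $R(x,y)$ has a prime factor in $\calB$ is $O(X^2P(z)/p)$.

\smallskip
\emph{Step 3: conclusion.} Compare this with \eqref{lower}. If $p$ is large enough, then for all large $X$ there are $\gg X^2/(\log X)^{2h}$ pairs $(x,y)\in[1,X]^2$ such that $R(x,y)$ has no prime factor in $\calB$. This property is preserved when $x$ and $y$ are divided by their greatest common divisor. A thin set accounts for only $\sum_{d\leq X}O(X/d)=O(X\log X)$ pairs, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We first put $U$ in a convenient form. Shrinking $U$ does no harm.

In case (A), choose coordinates in which $(1:0:\dots:0)\in U$. The hyperplanes then have equations $x_0+l_j(x_1,\dots,x_n)=0$. After rescaling $x_1,\dots,x_n$ the $l_j$ have integer coefficients. We add the hyperplane $x_0=0$ if it is absent, and put $R=\prod_j(x_0+l_j)$. We choose any imaginary quadratic field $K$ in which $\ell_1,\dots,\ell_s$ split.

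In case (B), we may assume that the complement of $U$ is non-empty. It consists of conjugate pairs $\alpha_j,\bar\alpha_j\in K\setminus\QQ$. Choose an integer $a\geq1$ with all $a\alpha_j\in\calO_K$, and put $\gamma_j(x,y)=a(x-\alpha_jy)$ and $R=\prod_jN_{K/\QQ}\circ\gamma_j$.

In both cases $U=\{R\neq0\}$. Fix $t_0\in U(\QQ)$. Choose a finite set of primes $\Sigma$ which satisfies Lemma \ref{fibres}(2) for every $\calE_i$, and which contains $2$, $3$, the $\ell_i$ and the bad primes of the curves $\calE_{i,t_0}$. In case (B) we also include the primes required for Proposition \ref{norm}.

Let $p>\max(r,s)$ be a sufficiently large prime. For each $i$, Theorem \ref{uniform} applied to $(\calE_{i,t_0},\ell_i,\Sigma,K)$ gives a $p$-character $\eta_i$. Let $\calL$ be the set of primes admissible for all the $\eta_i$. It has lower density at least $\frac12(1-s/p)>0$. By Proposition \ref{linear} in case (A), and by Proposition \ref{norm} in case (B), there is a non-thin set $T\subset U(\QQ)$ each point of which has an integral representative $\mathbf x$ with all prime factors of $R(\mathbf x)$ in $\Sigma\cup\calL$.

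Let $t\in T$. By Lemma \ref{fibres}, the curve $\calE_{i,t}$ is congruent to $\calE_{i,t_0}$ modulo $\ell_i$, and its bad primes outside $\Sigma$ are $\eta_i$-admissible. Theorem \ref{uniform} gives
\[
\rank\calE_{i,t}(L)\geq p-1\geq r,\qquad\text{where }L=K\Bigl[p^2\prod_{v\in\Sigma}v^{10}\Bigr].
\]
The field $L$ does not depend on $t$, so the first assertion is proved.

For $t\in T$ the set $\prod_i\calE_{i,t}(L)$ is Zariski dense in the fibre of $\calE_1\times_U\cdots\times_U\calE_s$ over $t$. The set $T$ is Zariski dense in $U$, since it is not thin. The projection to $U$ is open, so the union of these fibres is Zariski dense. This proves the second assertion. \qed

\end{document}
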